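# ARTIN VANISHING ON RIGID SEMIANALYTIC SETS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Let $X$ be an affinoid variety of dimension $d$ over an algebraically closed complete non-archimedean field of any characteristic. We show that a Zariski-constructible sheaf on $X$ has no étale cohomology above degree $d$. This settles a conjecture of Hansen, which was open in positive characteristic. The same bound holds on every subset of $X$ defined by finitely many weak inequalities. The proof uses blowing up charts and nearby cycles.

## 0. Introduction

Throughout, $K$ is an algebraically closed field, complete for a non-trivial non-archimedean absolute value, with valuation ring $K^\circ$ and residue field $k$. Its characteristic is arbitrary. An *affinoid variety* is the Berkovich spectrum $X=\mathcal M(A)$ of a quotient $A$ of a Tate algebra over $K$. Sheaves and cohomology refer to the étale topology of [**Ber 1**].

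A sheaf $F$ of $\mathbb Z/n$-modules on $X$ is *Zariski-constructible* if there are closed analytic subsets $X=Z_0\supset Z_1\supset\dots\supset Z_r=\emptyset$ such that $F$ is locally constant with finite stalks on each $Z_j\setminus Z_{j+1}$. Such sheaves, and their cohomology, are the same on $X$ as on the associated adic space [**Hub**, Theorem 8.3.5].

Call $F$ *algebraic* if it is pulled back from $\operatorname{Spec}A$. In characteristic zero, every Zariski-constructible sheaf is algebraic [**Han**]. In characteristic $p$ this fails. An equation $y^p-y=\sum_m a_mz^{-m}$ can define a covering of the punctured disk with an essential singularity at the origin, and such a covering gives Zariski-constructible sheaves that are not algebraic.

We also need some semianalytic sets. As in [**Sch**], a *basic set* of $X$ is one of the form

$$(1)\qquad \Sigma=\{\,x\in X\mid |f_a(x)|\le |g_a(x)|\ \ (1\le a\le m),\quad |f'_b(x)|<|g'_b(x)|\ \ (1\le b\le q)\,\},$$

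with all functions in $A$. A *Weierstrass domain* is a set $\{|g_1|\le1,\dots,|g_s|\le 1\}$ with $g_j\in A$; the empty set is one. For a locally closed subset $S\subset X$, let $F_S$ be the restriction of $F$ to $S$, extended by zero, and put
$$H^i_c(S,F)=H^i(X,F_S).$$
When $S$ is closed we drop the index $c$. In particular, supports are compact in the Berkovich topology, and not in the sense of [**Hub**].

The theorem of Artin and Grothendieck says that torsion sheaves on an affine variety have no cohomology above its dimension. Here is what is known for affinoid varieties.

**Theorem.** *Let $F$ be a Zariski-constructible sheaf of $\mathbb Z/n$-modules on an affinoid variety $X$ of dimension $d$. If $F$ is algebraic, and in particular if $\operatorname{char}K=0$, then $H^i(X,F)=0$ for $i>d$. For arbitrary $F$, one has $H^{2d}(X,F)=0$ provided that $d\geq1$ and $n$ is invertible in $K^\circ$.*

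*Proof.* Both statements are due to GABBER and ZAVYALOV [**GZ**, §1.2]. Earlier cases of the first are in [**Ber 3**, Theorem 6.1], [**Han**, Theorem 1.3] and [**BM**, Theorem 7.3]. ∎

HANSEN conjectured that the vanishing above degree $d$ holds for every Zariski-constructible sheaf, in every characteristic, when $n$ is invertible in $K^\circ$ [**Han**, Conjecture 1.2]. For non-algebraic sheaves, the top degree statement above is the only progress known to us. The conjecture is the case $\Sigma=X$ of the following result, proved in **(3.3)**. No condition on $n$ is needed.

**Main Theorem.** *Let $X$ be an affinoid variety of dimension $d$ and $F$ a Zariski-constructible sheaf of $\mathbb Z/n$-modules on $X$. If $\Sigma$ is a basic set defined with $q$ strict inequalities, then $H^i_c(\Sigma,F)=0$ for $i>d+q$. In particular, $H^i(X,F)=0$ for $i>d$.*

The passage from $X$ to its basic sets uses the device by which SCHOUTENS computes the closure of a semianalytic set [**Sch**, Lemma 3.1 and Proposition 3.2]. He blows up until one side of an inequality divides the other. The inequality then compares a single function with $1$, and that function can be replaced by a polynomial. We need only one chart of one blowing up at a time, so resolution of singularities, which confines [**Sch**] to characteristic zero, is not required. For $\Sigma=X$, we exhaust the locus where $F$ is locally constant by sets $\{|g|>1\}$. On the chart where $g$ divides $1$, such a set becomes the tube over an algebraic principal divisor contained in the special fibre of a model. The sheaf $F$ itself never has to be algebraized.

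Two further ingredients are borrowed. The study of smooth affinoid varieties through algebraic models and nearby cycles goes back to BERKOVICH [**Ber 3**], and is used in [**Han**] and [**BM**]. The estimate we need on a model is a form of the relative Artin vanishing of HANSEN and SCHOLZE [**HS**, §6]. We include a proof of it, but claim no novelty for that step.

Section 1 constructs the charts and their algebraic models. Section 2 contains the estimate for nearby cycles, and Section 3 the proof of the Main Theorem. In Section 4 we compare the cohomology of $X$ with that of a Weierstrass domain, under the hypothesis

$$(*)\qquad \operatorname{char}K>0,\quad\text{or}\quad n\text{ is invertible in }K^\circ .$$

**Runge Theorem.** *Let $X$ and $F$ be as in the Main Theorem, and assume $(*)$. For every Weierstrass domain $W\subset X$, the restriction map $H^d(X,F)\to H^d(W,F)$ is surjective.*

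This is an analogue of the theorem of ANDREOTTI and NARASIMHAN on Runge pairs of Stein spaces [**AN**]. It yields Artin vanishing on quasi-Stein spaces, and it is false without $(*)$. When $(*)$ fails, our proof of the Main Theorem takes the case $\Sigma=X$ from [**GZ**]. Otherwise it does not use the Theorem quoted above.

**0.1. Preliminaries.** We use the following facts from [**Ber 1**, §§4.2, 4.3, 5.1, 5.2]. Here $S$ is a locally closed subset of an affinoid variety $X$.

(P1) If $S'$ is open in $S$, there is a long exact sequence
$$\cdots\to H^{i-1}_c(S\setminus S',F)\to H^i_c(S',F)\to H^i_c(S,F)\to H^i_c(S\setminus S',F)\to\cdots.$$

(P2) If $S$ is an increasing union of relatively open subsets $S_N$, then $H^i_c(S,F)=\varinjlim H^i_c(S_N,F)$.

(P3) Let $\theta\colon X'\to X$ be a map of affinoid varieties. Suppose that $\theta^{-1}(S)\to S$ is bijective and induces isomorphisms on completed residue fields. Then $H^i_c(S,F)=H^i_c(\theta^{-1}(S),\theta^*F)$. Indeed, $\theta$ is a closed map, so it induces a quasi-immersion of germs, and [**Ber 1**, Proposition 4.3.4] applies. This covers affinoid subdomains and closed subvarieties containing $S$.

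(P4) Torsion sheaves on $X$ have no cohomology above a degree depending only on $\dim X$.

Zariski-constructible sheaves are stable under pull-back, and under $F\mapsto F_U$ for $U$ Zariski open. An affinoid variety is called *smooth* if its algebra is regular.

For a scheme $\mathcal X$ over a valuation ring of rank one, we write $\iota\colon\mathcal X_s\to\mathcal X$ and $j\colon\mathcal X_\eta\to\mathcal X$ for the special and generic fibres. A hat denotes $\pi$-adic completion, for any $\pi\in K$ with $0<|\pi|<1$. We quote four results.

**0.2. Proposition.** *Let $B_0$ be a flat $K^\circ$-algebra topologically of finite type, with $B_0\otimes K$ regular. Then $B_0\cong\widehat P$ for some flat $K^\circ$-algebra $P$ of finite presentation.*

*Proof.* See [**Elk**, Théorème 7 and Remarque 2(c), p. 588], or [**GZ**, §1.1]. A flat algebra of finite type over a valuation ring is finitely presented [**RG**, Corollaire 3.4.7]. ∎

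**0.3. Proposition.** *Let $\mathcal X=\operatorname{Spec}P$ be of finite presentation over $K^\circ$, and let $\ell$ be a prime invertible in $K^\circ$. There are isomorphisms*
$$H^i(\mathcal M(\widehat P\otimes K),\mathbb F_\ell)\cong H^i(\mathcal X_s,\iota^*\mathrm Rj_*\mathbb F_\ell),$$
*compatible with restriction to affine open subschemes of $\mathcal X$.*

*Proof.* See [**Ber 2**, §§4–5] or [**Hub**, Theorem 3.5.13]. ∎

**0.4. Proposition.** *In the situation of* **(0.3)**, *the complex $\mathrm Rj_*\mathbb F_\ell$ is bounded constructible and universally locally acyclic over $K^\circ$. It is the pull-back of a universally locally acyclic bounded constructible complex on a model of $\mathcal X$ over a finitely generated subring of $K^\circ$.*

*Proof.* See [**HS**, Theorem 4.1 and Proposition 3.7]. ∎

**0.5. Proposition.** *Let $\mathcal V$ be an affine scheme of finite type over a complete discrete valuation ring with algebraically closed residue field, in which $\ell$ is invertible. If $G$ is a constructible sheaf of $\mathbb F_\ell$-modules on $\mathcal V$, then $H^a(\mathcal V,G)=0$ for*
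$$a>\max\{\dim\operatorname{Supp}G_s,\ 1+\dim\operatorname{Supp}G_\eta\},$$
*where the empty set has dimension $-\infty$.*

*Proof.* This is GABBER's affine Lefschetz theorem, applied to the structure map of $\mathcal V$. See [**Ill**, §2] or [**ILO**, Exposé XV]. ∎

## 1. Blowing Up Charts

**1.1. Lemma.** *Let $X=\mathcal M(A)$ and $f,g\in A$. Let $A'$ be the quotient of $A\langle t\rangle/(gt-f)$ by its $g$-power torsion, and let $\theta\colon X'=\mathcal M(A')\to X$ be the natural map. Then $\theta$ identifies $X'\setminus\mathrm V(g)$ with the analytic domain $\{|f|\le|g|,\ g\ne0\}$ of $X$, and $\dim X'\le\dim X$.*

*Remark.* The variety $X'$ is the chart of the blowing up of $(f,g)$ on which $g$ divides $f$ with a quotient of absolute value at most $1$.

*Proof.* For $\epsilon\in K^*$, the function $g$ is a unit on $X_\epsilon=\{|g|\ge|\epsilon|\}$. Over $X_\epsilon$ there is thus no $g$-torsion, and $X'$ is given by the equation $t=f/g$. Hence $\theta^{-1}(X_\epsilon)$ is the Weierstrass domain $\{|f/g|\le1\}$ of $X_\epsilon$. Letting $\epsilon$ tend to zero proves the first assertion.

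Since $g$ is not a zero divisor in $A'$, every irreducible component of $X'$ meets some $\theta^{-1}(X_\epsilon)$. An irreducible affinoid variety has the same dimension as each of its non-empty affinoid subdomains. The bound on $\dim X'$ follows. ∎

**1.2. Proposition.** *Let $Y=\mathcal M(B)$ be smooth of dimension at most $d$, and let $h\in B$ be a unit with $|h|\le1$ on $Y$. There exist a flat finitely presented $K^\circ$-algebra $P$, an isomorphism $\widehat P\otimes K\cong B$, elements $u,v\in P$, and $\pi\in K$ with $0<|\pi|<1$, such that*

(i) *$uv=\pi$;*

(ii) *$\{|u|<1\}=\{|h|<1\}$ in $Y$;*

(iii) *$\dim(P\otimes K)\le d$.*

*Proof.* Choose $\pi$ so small that $|\pi/h|\le1$ on $Y$. Choose a surjection $K\langle T_1,\dots,T_r\rangle\to B$ sending $T_1$ to $h$ and $T_2$ to $\pi/h$, and let $B_0$ be the image of $K^\circ\langle T\rangle$. By **(0.2)**, we have $B_0=\widehat P$ with $P$ flat and finitely presented. Inverting an element of $1+\pi P$ does not change $\widehat P$, and we shall do so twice.

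Since $P/\pi^2P=B_0/\pi^2B_0$, there are $u,v_0\in P$ congruent modulo $\pi^2B_0$ to $h$ and $\pi/h$ respectively. Then $|u-h|<1$ on $Y$, which gives (ii). Moreover $uv_0=\pi e$ with $e\in1+\pi P$. Invert $e$ and put $v=v_0/e$. This gives (i).

By flatness, the irreducible components of $\operatorname{Spec}P$ are the closures of those of its generic fibre. If a component meets the special fibre, then its two fibres have the same dimension [**EGA**, IV, 14.3.10]. That dimension is at most $\dim(B_0\otimes k)=\dim B\le d$. The union of the remaining components is disjoint from $\mathrm V(\pi)$, so some element of $1+\pi P$ vanishes on it. Inverting this element gives (iii). ∎

## 2. Nearby Cycles along a Divisor

**2.1. Lemma.** *Let $\mathcal O$ be a complete discrete valuation ring with algebraically closed residue field, in which $\ell$ is invertible. Let $\mathcal X$ be an affine $\mathcal O$-scheme of finite type with $\dim\mathcal X_\eta\le d$. Let $\mathcal A$ be a bounded constructible complex of $\mathbb F_\ell$-modules on $\mathcal X$, universally locally acyclic over $\mathcal O$, with $\mathcal A_\eta$ concentrated in degree $0$. Let $u$ be a function on $\mathcal X$ which is invertible on $\mathcal X_\eta$, and let $D\subset\mathcal X_s$ be its zero set. Then*
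$$H^i_D(\mathcal X_s,\mathcal A_s)=0\qquad\text{for } i>d.$$

*Proof.* By local acyclicity, $\mathcal A_s$ is the complex of nearby cycles of $\mathcal A_\eta$. Therefore $\mathcal H^b(\mathcal A_s)$ vanishes for $b<0$, and has support of dimension at most $d-b$ for $b\geq0$ [**BBD**, 4.4.2]. For any affine open $\mathcal V\subset\mathcal X$, it follows from **(0.5)** that $H^a(\mathcal V,\mathcal H^b(\mathcal A))=0$ when $a+b>d+1$. Hence $H^m(\mathcal V,\mathcal A)=0$ for $m>d+1$.

Both $\mathcal X$ and $\mathcal X\setminus D$ are affine. The exact sequence
$$H^{m-1}(\mathcal X\setminus D,\mathcal A)\to H^m_D(\mathcal X,\mathcal A)\to H^m(\mathcal X,\mathcal A)$$
therefore gives

$$(1)\qquad H^m_D(\mathcal X,\mathcal A)=0\qquad\text{for } m>d+2.$$

Let $I$ be the absolute Galois group of the fraction field of $\mathcal O$. Local acyclicity also gives
$$\iota^*\mathrm Rj_*j^*\mathcal A\cong\mathcal A_s\otimes\mathrm R\Gamma(I,\mathbb F_\ell)$$
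[**SGA**, Th. finitude, Appendice, 2.10]. The cohomology of $I$ is $\mathbb F_\ell$ in degree $0$, is $\mathbb F_\ell(-1)$ in degree $1$, and vanishes in higher degrees. The triangle $\iota^!\mathcal A\to\mathcal A_s\to\iota^*\mathrm Rj_*j^*\mathcal A$ then shows that $\iota^!\mathcal A\cong\mathcal A_s(-1)[-2]$. Since $D\subset\mathcal X_s$, we obtain
$$H^i_D(\mathcal X_s,\mathcal A_s)(-1)\cong H^{i+2}_D(\mathcal X,\mathcal A).$$
By (1), this is zero for $i>d$. ∎

**2.2. Corollary.** *Let $\ell$ be invertible in $K^\circ$, let $P$ and $u$ be as in* **(1.2)**, *and put $\mathcal X=\operatorname{Spec}P$. Let $D$ be the zero set of $u$ in $\mathcal X_s$. Then*
$$H^i_D(\mathcal X_s,\iota^*\mathrm Rj_*\mathbb F_\ell)=0\qquad\text{for } i>d.$$

*Proof.* Put $\mathcal A=\mathrm Rj_*\mathbb F_\ell$. By **(0.4)**, the pair $(\mathcal X,\mathcal A)$ descends to a pair $(\mathcal X_0,\mathcal A_0)$ over a finitely generated subring $R_0\subset K^\circ$, with $\mathcal X_0$ affine and $\mathcal A_0$ universally locally acyclic. Enlarge $R_0$ so that it contains $\pi$ and $1/\ell$, and so that $u$, $v$ and the relation $uv=\pi$ descend. The generic fibre of $\mathcal X_0$ has dimension at most $d$, and $\mathcal A_0$ is concentrated in degree $0$ on it, since both facts can be checked over $K$.

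Let $\mathfrak p$ be the kernel of $R_0\to k$. It is non-zero, as it contains $\pi$. There is a discrete valuation ring $\mathcal O'$ of $\operatorname{Frac}R_0$ dominating $(R_0)_{\mathfrak p}$ [**EGA**, II, 7.1.7]. Embed $k$ and the residue field of $\mathcal O'$ in one algebraically closed field $\kappa$, compatibly over $R_0/\mathfrak p$. Then extend $\mathcal O'$ to a complete discrete valuation ring $\mathcal O$ with residue field $\kappa$ [**EGA**, $0_{\rm III}$, 10.3.1].

The map $R_0\to\mathcal O$ is injective. Hence $\pi\ne0$ in $\mathcal O$, and the relation $uv=\pi$ makes $u$ invertible on the generic fibre of $\mathcal X_0\otimes\mathcal O$. The base change of $(\mathcal X_0,\mathcal A_0,u)$ to $\mathcal O$ thus satisfies the hypotheses of **(2.1)**. Its special fibre is obtained from $(\mathcal X_s,\mathcal A_s,u)$ by extending scalars from $k$ to $\kappa$. An extension of algebraically closed fields does not change cohomology with supports, so **(2.1)** gives the result. ∎

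## 3. Vanishing on Semianalytic Sets

**3.1. Lemma.** *Let $Y$ be a smooth affinoid variety of dimension at most $d$. Let $h$ be a unit on $Y$ with $|h|\le1$, and put $S=\{|h|<1\}$. Let $\ell$ be a prime which is invertible in $K^\circ$ or equal to $\operatorname{char}K$. For every locally constant sheaf $L$ of $\mathbb F_\ell$-modules on $Y$ with finite stalks,*
$$H^i_c(S,L)=0\qquad\text{for } i>d.$$

*Proof.* We first reduce to constant coefficients. Fix $d$ and $\ell$, and suppose the lemma is false. By (P4), there is a largest $m>d$ such that $H^m_c(S,L)\ne0$ for some triple $(Y,h,L)$. We may take $Y$ connected.

Choose a finite étale surjection $\rho\colon Y'\to Y$ such that $\rho^*L$ is constant. The trace map $\rho_*\rho^*L\to L$ is surjective, and its kernel $L'$ is locally constant with finite stalks. By the choice of $m$, we have $H^{m+1}_c(S,L')=0$. Hence
$$H^m_c(\rho^{-1}(S),\rho^*L)=H^m_c(S,\rho_*\rho^*L)$$
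maps onto $H^m_c(S,L)$, and is non-zero. The lemma then fails for $(Y',h\circ\rho,\mathbb F_\ell)$. So it is enough to treat $L=\mathbb F_\ell$.

Let $W=Y\setminus S=\{|h|=1\}$. By (P1) and (P3), we have to show that

$$(1)\qquad H^i(Y,\mathbb F_\ell)\to H^i(W,\mathbb F_\ell)\quad\text{is surjective for } i=d\text{ and bijective for } i>d.$$

*Case 1. The prime $\ell$ is invertible in $K^\circ$.* Take $P$ and $u$ from **(1.2)**, and keep the notation of **(2.2)**. The affinoid variety attached to $P$ is $Y$. The one attached to $P[1/u]$ is $\{|u|=1\}=W$. By **(0.3)**, the map in (1) is the restriction
$$H^i(\mathcal X_s,\iota^*\mathrm Rj_*\mathbb F_\ell)\to H^i(\mathcal X_s\setminus D,\iota^*\mathrm Rj_*\mathbb F_\ell).$$
So (1) follows from **(2.2)** and the exact sequence of cohomology with supports in $D$.

*Case 2. The prime $\ell=p$ is the characteristic of $K$.* If $d=0$, then $Y$ is a finite set of $K$-points and (1) is clear. Assume $d\ge1$, and put $\wp(b)=b^p-b$. The structure sheaf of an affinoid variety $V$ has no higher étale cohomology [**Ber 1**, §4.2]. The Artin–Schreier sequence therefore gives
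$$H^1(V,\mathbb F_p)=\mathcal O(V)/\wp\,\mathcal O(V),\qquad H^i(V,\mathbb F_p)=0\quad(i\ge2).$$
It remains to prove surjectivity in degree $1$. If $b\in\mathcal O(W)$ has spectral norm less than $1$, then
$$b=\wp\Big(-\sum_{r\ge0}b^{p^r}\Big).$$
Thus $\wp\,\mathcal O(W)$ is an open subgroup of $\mathcal O(W)$. On the other hand, $W=\{|h^{-1}|\le1\}$ is a Weierstrass domain of $Y$, so $\mathcal O(Y)$ has dense image in $\mathcal O(W)$. This proves (1). ∎

**3.2. Proposition.** *Assume $(*)$. Let $X=\mathcal M(A)$ have dimension at most $d$, let $F$ be a Zariski-constructible sheaf of $\mathbb Z/n$-modules on $X$, and let $W\subset X$ be a Weierstrass domain. Then*
$$H^i_c(X\setminus W,F)=0\qquad\text{for } i>d.$$

*Remark.* Taking $W=\emptyset$ already proves HANSEN's conjecture.

*Proof.* We use induction on $\dim X$, the empty variety being trivial. The sheaf $F$ is a successive extension of Zariski-constructible sheaves killed by primes dividing $n$. So we may assume that $n$ is a prime $\ell$. By $(*)$, it is one of the primes allowed in **(3.1)**.

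Write $W=\{|g_1|\le1,\dots,|g_s|\le1\}$, and let $W_j$ be the domain defined by the first $j$ inequalities, with $W_0=X$. The open set $X\setminus W$ is filtered by the open sets $X\setminus W_j$, with successive differences $W_{j-1}\setminus W_j$. Each $W_{j-1}$ is affinoid of dimension at most $\dim X$. By (P1) and (P3), we may therefore assume that $W=\{|g|\le1\}$ for a single $g\in A$. By (P3), we may also assume that $A$ is reduced.

The regular locus of $\operatorname{Spec}A$ is open and dense, because $A$ is excellent and reduced. There is also a dense Zariski open subset on which $F$ is locally constant. By prime avoidance, we can choose a non-zero-divisor $f\in A$ such that $U=X\setminus\mathrm V(f)$ lies in both. After scaling $f$, we have $|f|\le1$ on $X$.

The variety $\mathrm V(f)$ has smaller dimension than $X$, so the induction hypothesis applies to it. By (P1), it remains to prove that

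$$(1)\qquad H^i_c(U\setminus W,F)=0\qquad\text{for } i>d.$$

The set $U\setminus W$ is defined by the two conditions $f\ne0$ and $|g|>1$. We exhaust it by sets defined by a single inequality. For $N\ge1$, put
$$S_N=\{\,x\in X\mid |f(x)g(x)^N|>1\,\}.$$
Since $|f|\le1$, every point of $S_N$ satisfies $f\neq0$ and $|g|>1$. In particular $S_N\subset S_{N+1}$. Conversely, a point with $f\ne0$ and $|g|>1$ lies in $S_N$ for large $N$. Thus

$$(2)\qquad U\setminus W=\bigcup_{N\ge1}S_N .$$

Fix $N$, and apply **(1.1)** to the pair $(1,fg^N)$. The resulting chart is the affinoid subdomain
$$Y_N=\{|fg^N|\ge1\},$$
on which $h=(fg^N)^{-1}$ is a unit with $|h|\le1$. This domain is contained in $U$. Hence $Y_N$ is smooth of dimension at most $d$, and $F$ is locally constant on it. Inside $Y_N$ we have $S_N=\{|h|<1\}$. By (P3) and **(3.1)**, we get $H^i_c(S_N,F)=0$ for $i>d$. Now (1) follows from (2) and (P2). ∎

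**3.3. Theorem.** *Let $X$ be an affinoid variety of dimension at most $d$, and $F$ a Zariski-constructible sheaf of $\mathbb Z/n$-modules on $X$. Let $\Sigma$ be a basic set defined with $q$ strict inequalities. Let $W\subset X$ be a Weierstrass domain, required to be empty if $(*)$ fails. Then*
$$H^i_c(\Sigma\setminus W,F)=0\qquad\text{for } i>d+q.$$

*Proof. Case 1: $q=0$.* We use induction on the number $m$ of weak inequalities, for all $X$, $F$ and $W$ at once. Let $m=0$. If $(*)$ holds, the assertion is **(3.2)**. Otherwise $\operatorname{char}K=0$ and $W=\emptyset$, and it is the theorem of [**GZ**] quoted in the introduction.

Let $m\ge1$, and write $\Sigma=\Sigma'\cap\{|f|\le|g|\}$, where $\Sigma'$ is defined by $m-1$ weak inequalities. The set $\Sigma\setminus W$ is the disjoint union of a relatively closed part and a relatively open part,
$$Z=(\Sigma'\setminus W)\cap\mathrm V(f,g),\qquad S=(\Sigma\setminus W)\setminus\mathrm V(g).$$
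The induction hypothesis, applied on the affinoid variety $\mathrm V(f,g)$, gives $H^i_c(Z,F)=0$ for $i>d$.

To treat $S$, let $\theta\colon X'\to X$ be the chart of **(1.1)**. The inequality $|f|\le|g|$ holds identically on $X'$, so
$$\theta^{-1}(S)=\big(\theta^{-1}(\Sigma')\setminus\theta^{-1}(W)\big)\setminus\mathrm V(g).$$
The sheaf $F'=(\theta^*F)_{X'\setminus\mathrm V(g)}$ is Zariski-constructible. From **(1.1)** and (P3) we obtain
$$H^i_c(S,F)=H^i_c\big(\theta^{-1}(\Sigma')\setminus\theta^{-1}(W),F'\big).$$
Here $\dim X'\le d$, the set $\theta^{-1}(W)$ is a Weierstrass domain, and $\theta^{-1}(\Sigma')$ is defined by $m-1$ weak inequalities. By induction, this group vanishes for $i>d$. An application of (P1) finishes this case.

*Case 2: $q\ge1$.* We use induction on $q$. Write $\Sigma=\Sigma'\cap\{|f|<|g|\}$, and put $\Sigma''=\Sigma'\cap\{|g|\le|f|\}$. Both $\Sigma'$ and $\Sigma''$ are defined with $q-1$ strict inequalities, and $\Sigma$ is open in $\Sigma'$ with complement $\Sigma''$. In the exact sequence
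$$H^{i-1}_c(\Sigma''\setminus W,F)\to H^i_c(\Sigma\setminus W,F)\to H^i_c(\Sigma'\setminus W,F),$$
both outer terms vanish for $i>d+q$. ∎

*Remark.* The bound is attained for every $0\le q\le d$. In the closed unit polydisk of dimension $d$, let $\Sigma$ be given by $|z_a|<1$ for $a\le q$ and $1\le|z_a|$ for $a>q$. Take $n>1$ invertible in $K^\circ$. The open disk has non-zero $H^2_c$, and the circle has non-zero $H^1$. By the Künneth formula, $H^{d+q}_c(\Sigma,\mathbb Z/n)\ne0$.

## 4. Runge Pairs

**4.1. Theorem.** *Assume $(*)$. Let $X$ be an affinoid variety of dimension at most $d$, let $F$ be a Zariski-constructible sheaf of $\mathbb Z/n$-modules on $X$, and let $W\subset X$ be a Weierstrass domain. Then $H^d(X,F)\to H^d(W,F)$ is surjective.*

*More generally, $H^d(\Sigma,F)\to H^d(\Sigma\cap W,F)$ is surjective for every basic set $\Sigma$ defined by weak inequalities.*

*Proof.* By (P1), the cokernel embeds in $H^{d+1}_c(\Sigma\setminus W,F)$. This group is zero by **(3.3)**. ∎

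A rigid analytic variety is *quasi-Stein* if it has an admissible affinoid covering $X_1\subset X_2\subset\cdots$ in which each member is a Weierstrass domain of the next. In the following statement, cohomology is computed on the adic space.

**4.2. Corollary.** *Assume $(*)$. Let $X=\bigcup X_r$ be quasi-Stein of dimension $d$. Let $F$ be a sheaf of $\mathbb Z/n$-modules which is Zariski-constructible on each $X_r$. Then $H^i(X,F)=0$ for $i>d$.*

*Proof.* There is an exact sequence
$$0\to{\varprojlim_r}^1H^{i-1}(X_r,F)\to H^i(X,F)\to\varprojlim_r H^i(X_r,F)\to0.$$
For $i>d$, the last term vanishes by **(3.3)**, and so does the first if $i>d+1$. For $i=d+1$, the system $H^d(X_r,F)$ has surjective transition maps by **(4.1)**, so its $\varprojlim^1$ vanishes too. ∎

The next corollary allows the strata themselves to have essential singularities. The sheaf $G_U$ in it need not be Zariski-constructible, even in characteristic zero.

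**4.3. Corollary.** *Assume $(*)$. Let $X=\mathcal M(A)$ have dimension $d$, and let $U=X\setminus\mathrm V(f)$ with $f\in A$. Let $G$ be a sheaf of $\mathbb Z/n$-modules on $U$ which is Zariski-constructible on every affinoid subdomain of $U$, and let $G_U$ be its extension by zero. Then $H^i(X,G_U)=0$ for $i>d$.*

*Proof.* The set $U$ is the increasing union of the open sets $\{|f|>|\epsilon|\}$, as $\epsilon\in K^*$ tends to zero. Each of them is the complement of a Weierstrass domain in the affinoid subdomain $\{|f|\ge|\epsilon|\}$ of $U$. Apply **(3.2)**, (P3) and (P2). ∎

**4.4. Example.** Hypothesis $(*)$ cannot be removed from **(4.1)**. Let $K$ have characteristic zero and residue characteristic $p$. Let $X$ be the disk $\{|z|\le|p|^{-2}\}$ and $W$ the disk $\{|z|\le1\}$. By the Kummer sequence, $H^1(-,\mathbb Z/p)$ of either disk is its group of units modulo $p$-th powers. We use the estimate
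$$\left|\binom{1/p}{m}\right|=|p|^{-m}\,|m!|^{-1}\le|p|^{-2m}.$$

A unit on $X$ has the form $c(1+w)$, with $c\in K^*$, $w(0)=0$ and $|w|<1$ on $X$. Then $|w|<|p|^2$ on $W$, so the binomial series for $(1+w)^{1/p}$ converges there. The map $H^1(X,\mathbb Z/p)\to H^1(W,\mathbb Z/p)$ is therefore zero.

However, the coefficients of $(1+pz)^{1/p}$ have absolute value $|m!|^{-1}\ge1$. So the unit $1+pz$ is not a $p$-th power on $W$, and $H^1(W,\mathbb Z/p)\ne0$.

## References

[**AN**] A. Andreotti and R. Narasimhan, *A topological property of Runge pairs*, Ann. of Math. 76 (1962).

[**BBD**] A. Beilinson, J. Bernstein and P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

[**Ber 1**] V. Berkovich, *Étale cohomology for non-Archimedean analytic spaces*, Publ. Math. IHÉS 78 (1993).

[**Ber 2**] V. Berkovich, *Vanishing cycles for formal schemes*, Invent. Math. 115 (1994).

[**Ber 3**] V. Berkovich, *Vanishing cycles for formal schemes II*, Invent. Math. 125 (1996).

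[**BM**] B. Bhatt and A. Mathew, *The arc-topology*, Duke Math. J. 170 (2021).

[**EGA**] A. Grothendieck and J. Dieudonné, *Éléments de géométrie algébrique*, Publ. Math. IHÉS (1960–1967).

[**Elk**] R. Elkik, *Solutions d'équations à coefficients dans un anneau hensélien*, Ann. Sci. École Norm. Sup. 6 (1973).

[**GZ**] O. Gabber and B. Zavyalov, *Algebraization techniques and rigid-analytic Artin–Grothendieck vanishing*, arXiv:2402.08741.

[**Han**] D. Hansen, *Vanishing and comparison theorems in rigid analytic geometry*, Compos. Math. 156 (2020).

[**HS**] D. Hansen and P. Scholze, *Relative perversity*, Comm. Amer. Math. Soc. 3 (2023).

[**Hub**] R. Huber, *Étale cohomology of rigid analytic varieties and adic spaces*, Vieweg, 1996.

[**Ill**] L. Illusie, *Perversité et variation*, Manuscripta Math. 112 (2003).

[**ILO**] L. Illusie, Y. Laszlo and F. Orgogozo (eds.), *Travaux de Gabber sur l'uniformisation locale et la cohomologie étale des schémas quasi-excellents*, Astérisque 363–364 (2014).

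[**RG**] M. Raynaud and L. Gruson, *Critères de platitude et de projectivité*, Invent. Math. 13 (1971).

[**Sch**] H. Schoutens, *Closure of rigid semianalytic sets*, J. Algebra 198 (1997).

[**SGA**] P. Deligne, *Cohomologie étale (SGA 4½)*, Lecture Notes in Math. 569, Springer, 1977.
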